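# SPECTRAL FORM FACTOR OF WIGNER MATRICES: CROSSOVER AND OSCILLATIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Gaussian unitary ensemble the ramp of the spectral form factor carries small oscillations, and it meets the plateau through an Airy crossover. Both effects are of relative order $1/N$ or smaller. We determine them for every complex Wigner matrix with finite moments, discrete entries included. At times of order $N$ the form factor, itself of order $N$, equals the Laguerre formula of Brézin and Hikami at an explicitly shifted time, up to an additive error $N^{-1/2+\varepsilon}$. The Airy crossover is therefore universal. The oscillations have a universal frequency, but their amplitude depends exponentially on the fourth cumulant of the entries. The plateau is flat to all orders in $1/N$ up to times $N^{3/2-\varepsilon}$.

## 1 Introduction

The spectral form factor of a random Hamiltonian rises along a ramp and saturates at the Heisenberg time. For the Gaussian unitary ensemble (GUE), Brézin and Hikami [1] showed that it is an integral of the density of states of the Laguerre ensemble. This identity describes the oscillations on the ramp and the Airy crossover at $t=2N$. It is tied to the Gaussian weight, so it does not tell which of these features survive for other matrices.

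The identity was extended and analysed by Okuyama [2] and Forrester [3]. Exact formulas were also found for the Laguerre ensemble and for Brownian motion on the unitary group [4]. A leading-order formula for general unitary ensembles is discussed in [5]. For Wigner matrices, Cipolloni, Erdős and Schröder [6] proved the leading-order asymptotics for $t\ll N^{5/11}$, and Landon and Sosoe [7] obtained nearly optimal variance bounds for rough test functions in the bulk. We know of no result which reaches the crossover or the oscillations. These require the form factor at $t\sim N$ with relative errors below $N^{-1}$ and $N^{-2}$ respectively.

In this article we obtain this precision. We first extend the identity of [1] to an arbitrary external source, where it involves the Fourier transform of a Blaschke product. We then take the source to be a Wigner matrix, following Johansson [8], and reduce the phase of the product to a cubic.

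To remove the Gaussian part of the matrix, we extrapolate in its variance. This is a weak form of the reverse heat flow [9], and it uses the derivative estimates of the four moment method [10]. The reverse heat flow needs a smooth law of the entries, and the matching of many moments [11] needs a law with enough points in its support. The extrapolation needs neither.

## 2 Universal behavior of the form factor

Let $M$ be an $N\times N$ Hermitian matrix with independent entries on and above the diagonal. For $i<j$, $\sqrt N M_{ij}$ has the law of a fixed complex variable $\xi$ with $\langle\xi\rangle=\langle\xi^2\rangle=0$ and $\langle|\xi|^2\rangle=1$. The entries $\sqrt N M_{ii}$ have the law of a fixed centered real variable $\xi_d$. All moments are assumed finite. We put

$$\kappa=\langle|\xi|^4\rangle-2,\qquad \nu=\langle\xi_d^2\rangle-1,$$

$$Z(t)=\langle{\rm Tr}\,e^{itM}\rangle,\qquad F(t)=\langle|{\rm Tr}\,e^{itM}|^2\rangle,\qquad S(t)=F(t)-|Z(t)|^2 .$$

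For the GUE, $\kappa=\nu=0$, and the result of [1] reads, with Laguerre polynomials $L_j$,

$$S_{\rm GUE}(t)=\int_0^{t^2/N}e^{-x}\sum_{j=0}^{N-1}L_j(x)^2\,dx. \tag{2.1}$$

We write $\tau=t/N$. For $\tau\le2$ we set $\tau=2\sin\alpha$ with $0\le\alpha\le\pi/2$. The ramp and the crossover are described by

$$r(\tau)=\frac{2\alpha+\sin2\alpha}{\pi},\qquad \mathcal A(y)=\int_y^\infty(u-y)\,{\rm Ai}(u)^2\,du .$$

Let $\zeta_*(\tau)=[\frac{3\pi}2(1-r(\tau))]^{2/3}$ for $\tau\le2$, and $\zeta_*(\tau)=4^{1/3}(2-\tau)$ for $\tau\ge2$. This function has a Lipschitz derivative. Define

$$\Sigma_N(t)=N-\mathcal A\big(-N^{2/3}\zeta_*(t/N)\big),\qquad \Delta(\tau)=\frac\tau2\Big[\nu+\kappa\Big(1-\frac{\tau^2}2\Big)\Big]. \tag{2.2}$$

**Theorem 1.** *For every $\varepsilon>0$, uniformly for $\tau$ in compact subsets of $(0,\infty)$,*

$$S(t)=\Sigma_N(t+\Delta(\tau))+O(N^{-1/2+\varepsilon})=S_{\rm GUE}(t+\Delta(\tau))+O(N^{-1/2+\varepsilon}). \tag{2.3}$$

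*The same holds for $F$. In particular, uniformly for bounded $y$,*

$$S\big(2N+\kappa-\nu+(N/4)^{1/3}y\big)=N-\mathcal A(y)+O(N^{-1/2+\varepsilon}). \tag{2.4}$$

To describe the oscillations, set

$$\Theta=N(4\alpha+2\sin2\alpha)+2\nu\sin2\alpha+\kappa\sin4\alpha,$$

$$\mathcal D=\frac{e^{-4\kappa\sin^22\alpha}-\cos^2\alpha\;e^{-4\nu\sin^2\alpha-2\kappa\sin^22\alpha}}{\sin^2\alpha}. \tag{2.5}$$

For the GUE, $\mathcal D=1$.

**Theorem 2.** *Let $I\subset(0,2)$ be a compact interval and $\varepsilon>0$. There are functions $r_N$ with $\|r_N-r\|_{C^3(I)}=O(N^{-1+\varepsilon})$ such that, uniformly for $\tau\in I$,*

$$S(t)=Nr_N(\tau)-\frac{\mathcal D\sin\Theta}{16\pi N\sin\alpha\cos^3\alpha}+O(N^{-3/2+\varepsilon}). \tag{2.6}$$

*The oscillation is of leading order in the second derivative:*

$$N S''(t)=\frac{\mathcal D\sin\Theta-\sin^2\alpha}{\pi\sin\alpha\cos\alpha}+O(N^{-1/2+\varepsilon}). \tag{2.7}$$

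**Theorem 3.** *For all $\varepsilon,D>0$, uniformly for $2N+N^{1/3+\varepsilon}\le t\le N^{3/2-\varepsilon}$, we have $F(t)=N+O(N^{-D})$ and $Z(t)=O(N^{-D})$.*

The proofs use three standard consequences of the local semicircle law [12]. Let $W$ be a Wigner matrix as above and $\epsilon>0$. Each statement holds with probability at least $1-N^{-D}$ for every $D$ and large $N$, with constants depending only on the moment bounds.

* (i) $\|W\|\le3$, and the eigenvalue counting function is uniformly within $N^\epsilon$ of its semicircle value.
* (ii) All components of the normalized eigenvectors are at most $N^{\epsilon-1/2}$ in modulus.
* (iii) For deterministic unit vectors $v,w$ and $|{\rm Im}\,z|\ge N^{-1/10}$,
$$|v^*[(W-z)^{-1}-m_{sc}(z)]w|\le N^{\epsilon-1/2}(1+|{\rm Im}\,z|^{-1}),$$
where $m_{sc}$ is the Stieltjes transform of the semicircle law. For large $|z|$ this follows from the case of bounded $z$ by the maximum principle.

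## 3 Form factor with an external source

Let $A$ be a fixed Hermitian matrix with eigenvalues $a_j$, and let $V$ be a GUE matrix with $\langle|V_{ij}|^2\rangle=1$. For $\sigma,t>0$ put $T={\rm Tr}\,e^{it(A+\sqrt\sigma V)}$ and $\eta=\sigma t$. We denote by $\langle\cdot\rangle_A$ the average over $V$, and define

$$B(x)=\prod_{j=1}^N\frac{x-a_j-i\eta/2}{x-a_j+i\eta/2},\qquad \psi(k)=\frac1{2\pi}\int (B(x)-1)e^{-ikx}dx. \tag{3.1}$$

**Lemma 1.** *For every $N$ and $A$,*

$$\langle T\rangle_A=-\frac{\overline{\psi(t)}}\eta,\qquad \langle|T|^2\rangle_A-|\langle T\rangle_A|^2=N-Q,\qquad Q=\int_0^\infty k\,|\psi(t+k)|^2dk. \tag{3.2}$$

*Proof.* The starting point is that of [1] and of Kunz and Shapiro [13]. By continuity we may take the $a_j$ distinct. By the Harish-Chandra–Itzykson–Zuber formula, symmetric functions of the eigenvalues $\lambda$ are averaged with the weight ${\rm Van}(\lambda)/{\rm Van}(a)$ times the Gaussian density of mean $a$ and variance $\sigma$. Here Van is the Vandermonde determinant. Since it is harmonic, the integral of $e^{iu\cdot\lambda}$ against this weight is

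$$e^{iu\cdot a-\sigma|u|^2/2}\,{\rm Van}(a+i\sigma u)/{\rm Van}(a).$$

Put $w_j=\prod_{l\ne j}(1+i\eta/(a_j-a_l))$ and $d_{jl}=a_j-a_l$. Taking $u=te_j$ and $u=t(e_j-e_l)$ gives

$$\langle T\rangle_A=\sum_jw_je^{(ia_j-\eta/2)t},\qquad \langle|T|^2\rangle_A=N+\sum_{j,l}w_j\bar w_l\,e^{(id_{jl}-\eta)t}\Big[1+\frac{\eta^2}{(d_{jl}+i\eta)^2}\Big].$$

The terms $j=l$ could be included because the bracket then vanishes. For $k>0$ the residue theorem gives $\overline{\psi(k)}=-\eta\sum_jw_je^{(ia_j-\eta/2)k}$. The lemma follows from $\int_0^\infty ke^{(id-\eta)k}dk=-(d+i\eta)^{-2}$. ∎

For $A=0$ one has $\psi(k)=\eta e^{-\eta k/2}L_N'(\eta k)$, and (3.2) is the identity of [1].

## 4 Extrapolation from a Gaussian component

For $0\le s\le1/2$ and $q=1-s$ we define

$$M_s=A+\sqrt{s/N}\,V,\qquad A_{ii}=M_{ii},\qquad A_{ij}=q^{-1}\theta_{ij}M_{ij}\quad(i<j), \tag{4.1}$$

where the $\theta_{ij}$ are independent Bernoulli variables of mean $q^3$. Then $M_0=M$, and the moments of order at most three of the off-diagonal entries of $M_s$ do not depend on $s$.

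The matrix $A/\sqrt q$ is a Wigner matrix. The entries $\sqrt NA_{ij}$ have variance $q$ and fourth cumulant $\kappa_s$, and the entries $\sqrt NA_{ii}$ have variance $q+\nu_s$, where

$$\kappa_s=(\kappa+2)/q-2q^2,\qquad \nu_s=\nu+s .$$

We write $G(z)=(A-z)^{-1}$. The Stieltjes transform $m(z)$ of the semicircle density $\rho_q$ of variance $q$ satisfies

$$z=-\frac1m-qm,\qquad m'=\frac{m^2}{1-qm^2}. \tag{4.2}$$

**Lemma 2.** *Let $c,\varepsilon>0$, $0<\epsilon<\varepsilon/2$, $cN\le t\le N^{3/2-\varepsilon}$ and $\Lambda=N^\epsilon\tau$. Let $U_s$ be any of $Z,F,S$ for the matrix $M_s$. For fixed $n$ and $ns\le1/2$,*

$$U_0(t)=\sum_{l=1}^n(-1)^{l-1}\binom nl U_{ls}(t)+O\big(N^3(s\Lambda^4)^n\big). \tag{4.3}$$

*Proof.* We show that $\partial_s^nZ_s=O(N^{3/2}\Lambda^{4n})$ and $\partial_s^nF_s=O(N^3\Lambda^{4n})$. The bound for $S_s$ then follows from the product rule, and (4.3) is the usual estimate of an $n$-th finite difference.

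For an off-diagonal entry $w=\sqrt N(M_s)_{ij}$ and a standard complex Gaussian $g$,

$$\langle f(w)\rangle=q^3\langle f(\xi/q+\sqrt s\,g)\rangle+(1-q^3)\langle f(\sqrt s\,g)\rangle .$$

By the heat equation, $\partial_s^p\langle f(w)\rangle$ is a finite sum of terms $\int\partial^af\,d\mu$ with $|a|\le2p$. The measures $\mu$ have absolute moments bounded uniformly in $s$. For $p\ge1$ this functional annihilates cubic polynomials. Subtracting from $f$ its cubic Taylor polynomial, and using the integral form of the remainder, we may therefore arrange that $4\le|a|\le2p+2$. For a diagonal entry the heat equation gives directly $|a|=2p\ge2$.

Next we bound derivatives with respect to the entries. By (i) and (ii), the resolvent of $M_s$ has entries $O(\Lambda)$ on the boundary of the rectangle with corners $\pm4\pm i/t$. Since $N^{\epsilon-1/2}\Lambda\to0$, the resolvent expansion shows that this remains true if at most $n$ independent entries are replaced by arbitrary values of modulus at most $N^{\epsilon-1/2}$. On this contour $|e^{itz}|\le e$. Cauchy's formula thus bounds a derivative of order $a$ of ${\rm Tr}\,e^{itM_s}$ in the rescaled entries by

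$$CN\Lambda\,(\Lambda N^{-1/2})^a .$$

Larger values of the entries, and the failure of (i) or (ii), have weight smaller than any power of $N$. There we use Duhamel's bound $CNt^a$.

Now distribute the $n$ derivatives in $s$ among the entries. Since $\Lambda\le N^{1/2}$, each off-diagonal entry which is differentiated gives a factor at most $C\Lambda^4N^{-2}$, and there are fewer than $N^2$ choices. Each diagonal entry gives $C\Lambda^2N^{-1}$, with $N$ choices. The remaining prefactor is $N\Lambda\le N^{3/2}$ for $Z$, and its square for $F$. ∎

The coefficients in (4.3) add up to one. From now on we apply Lemma 1 to (4.1) conditionally on $A$, so that $\sigma=s/N$ and $\eta=s\tau$.

## 5 The plateau

We prove Theorem 3. We may assume that $\varepsilon$ is small. Take $\epsilon=\varepsilon/8$, the step $N^{-\varepsilon}\tau^{-4}$ in (4.3), and $n$ large. It then suffices to treat $M_s$ with $s=lN^{-\varepsilon}\tau^{-4}$, $1\le l\le n$, on the event (i) for $A$.

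The imaginary part of (4.2) gives ${\rm Im}\,m(x+iv)\le g(v)$, where $g>0$ solves $1/g-qg=v$. The function $g$ is decreasing, has a bounded second derivative, and satisfies $g(s)=1$. Since $\tau\ge2$, we have $g(\eta/2)\le1$. By (i), ${\rm Im}\,{\rm Tr}\,G(x+iv)\le Ng(v)+CN^\epsilon/v$ for all $v>0$. With $y=\min(\eta/4,N^{-1/3})$ we obtain, for all real $x$,

$$\log|B(x-iy)|=\int_{\eta/2-y}^{\eta/2+y}{\rm Im}\,{\rm Tr}\,G(x+iv)\,dv\le2Ny+CN^\epsilon .$$

For $k>0$, write $\psi(k)$ as the integral of $B(z)e^{-ikz}/2\pi$ along the boundary of the half-strip $|{\rm Re}\,z|\le N$, ${\rm Im}\,z\le-y$. This region contains all the poles. On its vertical sides $|B|\le(1+\eta/(N-3))^N\le C$. Hence

$$|\psi(k)|\le CN\exp\big(-y(k-2N)+CN^\epsilon\big),\qquad k\ge t. \tag{5.1}$$

If $t\le3N$, then $y=N^{-1/3}$ and $y(t-2N)\ge N^\varepsilon$. If $t\ge3N$, then $y(t-2N)\ge N^\varepsilon/12$, because $\eta t\ge N^{3-\varepsilon}/t^2\ge N^\varepsilon$. Thus $Q$ and $\psi(t)/\eta$ are smaller than any power of $N$, and Theorem 3 follows from (3.2). ∎

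## 6 Crossover near the Heisenberg time

Fix $\tau_0>0$ and a small $\delta>0$. For $\tau\ge2+N^{-2/3+\delta}$, Theorem 1 follows from Theorem 3, so we assume $\tau_0\le\tau\le2+N^{-2/3+\delta}$.

We use (4.3) with step $N^{-\delta}$, $\epsilon=\delta/8$ and $n\ge20/\delta$. Its error is then $O(N^{-7})$, and it remains to study $M_s$ with $s=lN^{-\delta}$. The symbol $O_*$ denotes a bound up to a factor $N^{C\delta}$, with $C$ independent of $\delta$. We work on the event (i) for $A$, with exponent $\delta$. Its complement is negligible because $|T|\le N$.

Define

$$\mathcal L(z)={\rm Tr}\log(z-A)-N\!\int\log(z-a)\rho_q(a)\,da,\qquad X(x)=-2\,{\rm Im}\,\mathcal L(x+i\eta/2).$$

By (i), $X$ and each of its derivatives in $x$ and $\tau$ are $O_*(1)$. From (3.1), $B(x)e^{-itx}=e^{iNp(x)}$, where

$$p=p_0+\frac XN,\qquad p_0(x)=-2\,{\rm Im}\!\int\log(x+i\eta/2-a)\rho_q(a)\,da-\tau x. \tag{6.1}$$

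We have $p_0'=2\,{\rm Im}\,m(x+i\eta/2)-\tau$. Therefore $p'$ approaches $\sqrt{(4-x^2)_+}-\tau$ uniformly on the line, and with any fixed number of derivatives on compact subsets of $(-2,2)$, provided $\delta$ is small.

Choose a symmetric compact interval $J_0\subset(-2,2)$ outside which $\sqrt{(4-x^2)_+}\le\tau_0/2$. Choose a slightly larger one $J$, and a smooth cutoff $\chi$ supported in $J$ and equal to one near $J_0$. The next two lemmas are proved in Appendices A and B.

**Lemma 3.** *For large $N$ there are real numbers $p_c,\zeta$ and an increasing diffeomorphism $h$ from an interval onto $J$, with $h(0)\in J_0$, such that*

$$p(h(u))=p_c+\zeta u-u^3/3 . \tag{6.2}$$

*The quantities $\zeta$, $\|h\|_{C^{20}}$ and $1/h'$ are bounded uniformly in $N$, $\tau$ and $A$.*

**Lemma 4.** *For bounded $x,\tilde x$, let $m,\tilde m$ be the values of $m$ at $x+i\eta/2$ and $\tilde x+i\eta/2$. Put $v_j=q^j/j+\nu_s\delta_{j1}+\frac12\kappa_s\delta_{j2}$ and*

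$$\mathcal E(x)={\rm Im}\big(\nu_sm^2+\tfrac12\kappa_sm^4\big),\qquad \Gamma(x,\tilde x)=4\sum_{j\ge1}v_j\,{\rm Im}(m^j)\,{\rm Im}(\tilde m^j). \tag{6.3}$$

*Up to errors $O_*(N^{-1/2})$, we have $\langle X\rangle=\mathcal E$ and $\langle X'\rangle=\mathcal E'$. With the same error, the characteristic function of $(X(x),X(\tilde x))$ at bounded arguments is that of a Gaussian vector with mean $\mathcal E$ and covariance $\Gamma$.*

We first evaluate $Q$ for fixed $A$. Write $\hat f(k)=\frac1{2\pi}\int fe^{-ikx}dx$ and $\mathcal Q(f)=\int_0^\infty k|\hat f(k)|^2dk$. Outside $J_0$ we have $p'\le-\tau_0/4$. Repeated integration by parts therefore gives, for $f=\chi e^{iNp}$ and $k\ge0$,

$$\psi(t+k)=\hat f(k)+O((N+k)^{-5}),\qquad Q=\mathcal Q(f)+O(N^{-3}).$$

For any smooth $f$ of compact support,

$$\mathcal Q(f)=-\frac1{4\pi^2}\iint f'(x)\overline{f'(y)}\log|x-y|\,dx\,dy+\frac1{4\pi i}\int f'\bar f\,dx .$$

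The last term is invariant under the substitution $x=h(u)$. Putting $\tilde f=f\circ h$ and integrating by parts in the first term, we get

$$\mathcal Q(f)=\mathcal Q(\tilde f)-\frac1{4\pi^2}\iint\tilde f(u)\overline{\tilde f(v)}R(u,v)\,du\,dv, \tag{6.4}$$

$$R(u,v)=\partial_u\partial_v\log\frac{h(u)-h(v)}{u-v}=\frac{h'(u)h'(v)}{(h(u)-h(v))^2}-\frac1{(u-v)^2}.$$

The kernel $R$ is regular on the diagonal, with bounded derivatives.

Outside $h^{-1}(J_0)$ we have $\zeta-u^2\le-c(1+u^2)$. The cutoff in $\tilde f$ can thus be removed by integration by parts. For $k\ge0$, the Fourier transform of $\tilde f$ equals

$$e^{iNp_c}N^{-1/3}{\rm Ai}(N^{-1/3}k-N^{2/3}\zeta)+O((N+k)^{-5}).$$

It follows that

$$\mathcal Q(\tilde f)=\mathcal A(-N^{2/3}\zeta)+O(N^{-3}). \tag{6.5}$$

By van der Corput's lemma for a cubic phase, the double integral in (6.4) is $O(N^{-2/3})$, and $\psi(t)=O(N^{-1/3})$. Averaging (3.2) over $A$ gives

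$$F_s(t)=N-\big\langle\mathcal A(-N^{2/3}\zeta)\big\rangle+O_*(N^{-2/3}),\qquad Z_s(t)=O_*(N^{-1/3}). \tag{6.6}$$

Let $\Delta_s$ be the shift (2.2) with parameters $\kappa_s,\nu_s$. We claim that

$$\big\langle\mathcal A(-N^{2/3}\zeta)\big\rangle=\mathcal A\big(-N^{2/3}\zeta_*(\tau+\Delta_s/N)\big)+O_*(N^{-1/2}). \tag{6.7}$$

*The case $d=2-\tau\ge N^{-2/3}$.* By (4.2), $p_0'=0$ is equivalent to $|m|=1$ and ${\rm Im}\,m=\sin\alpha$. There are two solutions,

$$x_\pm^0=\pm(1+q)\cos\alpha,\qquad m_+=-e^{-i\alpha},\quad m_-=e^{i\alpha},\qquad p_0''(x^0_\pm)=\mp\frac{2\sin2\alpha}{|1-qe^{2i\alpha}|^2}. \tag{6.8}$$

Using $\int\log(z-a)\rho_q(a)\,da=-\log(-m)+qm^2/2$, we find

$$p_0(x_\pm^0)=-\pi\pm\pi(1-r(\tau)).$$

The quantities $x_+^0-x_-^0$ and $|p_0''(x^0_\pm)|$ are of order $\sqrt d$. The critical points $x_\pm$ of $p$ therefore lie within $O_*(N^{-1}d^{-1/2})$ of $x^0_\pm$. Put $X_\pm=X(x^0_\pm)$ and $Y=N(p(x_+)-p(x_-))/2\pi$. Then

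$$Y=N(1-r)+\frac{X_+-X_-}{2\pi}+O_*(N^{-1}d^{-1/2}),\qquad X_+-X_-=O_*(\sqrt d). \tag{6.9}$$

By (6.2), $p(x_+)-p(x_-)=\frac43\zeta^{3/2}$. Hence $\mathcal A(-N^{2/3}\zeta)=\mathfrak a(Y)$, where $\mathfrak a(Y)=\mathcal A(-(3\pi Y/2)^{2/3})$. The Airy asymptotics give $\mathfrak a'=O(1)$ and $\mathfrak a''=O(1/Y)$ for $Y\ge c$. Since $Y$ is of order $Nd^{3/2}$, Taylor's formula yields

$$\langle\mathfrak a(Y)\rangle=\mathfrak a(\langle Y\rangle)+O_*(N^{-1}d^{-1/2}).$$

By Lemma 4 and $r'=\frac2\pi\cos\alpha$, up to $O_*(N^{-1/2})$,

$$\langle X_\pm\rangle=\mp\big(\nu_s\sin2\alpha+\tfrac12\kappa_s\sin4\alpha\big)=\mp\pi r'(\tau)\Delta_s . \tag{6.10}$$

As $r''=O(d^{-1/2})$, we obtain $\langle Y\rangle=N(1-r(\tau+\Delta_s/N))+O_*(N^{-1/2})$. This proves (6.7) in this case.

*The case $|\tau-2|\le N^{-2/3+\delta}$.* Let $x_0=h(u_0)$ be the point where $p'$ is maximal, and let $\mu=p'(x_0)$. Evaluating $p'(h)h'=\zeta-u^2$ and its first two derivatives at $u_0$ gives

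$$\mu h'=\zeta-u_0^2,\qquad \mu h''=-2u_0,\qquad p'''h'^3+\mu h'''=-2 .$$

Therefore $\zeta=(2/|p'''(x_0)|)^{1/3}\mu+O(\mu^2)$.

At $\tau=2$ and $x=0$, (4.2) gives

$$m=i,\qquad m'=-\frac1{1+q},\qquad p_0'''=-\frac4{(1+q)^3},\qquad \partial_\tau p_0'=-\frac2{1+q}.$$

Since $x_0=O_*(1/N)$, we have $\mu=p_0'(0)+X'(0)/N+O_*(N^{-2})$. Thus

$$\zeta=4^{1/3}\Big[2-\tau+\frac{(1+q)X'(0)}{2N}\Big]+O_*(N^{-4/3}).$$

By Lemma 4, $\langle X'(0)\rangle=-2(\nu_s-\kappa_s)/(1+q)+O_*(N^{-1/2})$, and $\nu_s-\kappa_s=\Delta_s(2)$. Hence $\langle\zeta\rangle=\zeta_*(\tau+\Delta_s/N)+O_*(N^{-4/3})$. The fluctuations of $N^{2/3}\zeta$ are $O_*(N^{-1/3})$, so Taylor's formula gives (6.7) again.

It remains to extrapolate. We have $\Sigma_N'=O(1)$ and $\Sigma_N''=O(N^{-2/3})$. So (6.6) and (6.7) give

$$S_s(t)=\Sigma_N(t)+\Delta_s\Sigma_N'(t)+O_*(N^{-1/2}),$$

and the same for $F_s$. The shift $\Delta_s$ is smooth in $s$, so the sum in (4.3) replaces it by $\Delta$ up to $O(N^{-n\delta})$. Taking $\delta$ small proves the first equality in (2.3), for $S$ and for $F$. The second follows by applying the first to the GUE. Finally, (2.4) follows from $\Delta(2)=\nu-\kappa$. ∎

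## 7 Oscillatory behavior of the form factor

We now keep $\tau$ in a compact subset of $(0,2)$, so that $\zeta$ is bounded below. We call a term *slow* if it and its first three derivatives in $\tau$ are $O_*(1)$.

For large $y$ the Airy asymptotics give, with a constant $c_0$,

$$\mathcal A(-y)=\frac{2y^{3/2}}{3\pi}+y^{-3/2}\Big[c_0-\frac1{8\pi}\sin\frac{4y^{3/2}}3\Big]+O(y^{-3}). \tag{7.1}$$

We evaluate the double integral in (6.4) by stationary phase at $u_\pm=\pm\sqrt\zeta$. The two mixed terms contribute

$$-\frac{\sin2\pi Y}{2\pi N\sqrt\zeta}\Big[\frac{h'(u_+)h'(u_-)}{(x_+-x_-)^2}-\frac1{4\zeta}\Big].$$

The second part cancels the oscillation in (7.1). In the first we use $|p''_\pm|\,h'(u_\pm)^2=2\sqrt\zeta$, where $p_\pm''=p''(x_\pm)$. The two diagonal terms are $1/N$ times smooth functions of $\zeta$ and of finitely many derivatives of $p$ at $x_\pm$. Therefore

$$Q=Y+\frac{\rm slow}N-\frac{\sin2\pi Y}{\pi N|p''_+p''_-|^{1/2}(x_+-x_-)^2}+O_*(N^{-2}).$$

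Stationary phase also gives

$$\psi(t)=\sum_\pm\frac{e^{iNp(x_\pm)\mp i\pi/4}}{\sqrt{2\pi N|p''_\pm|}}+O(N^{-3/2}). \tag{7.2}$$

By the implicit function theorem, $Y-N(1-r)$ is slow. Inserting these results in (3.2), we find

$$\langle|T|^2\rangle_A=Nr+{\rm slow}+\frac{\sin2\pi Y}{\pi N|p''_+p''_-|^{1/2}}\Big[\frac1{(x_+-x_-)^2}+\frac1{\eta^2}\Big]+O_*(N^{-2}).$$

Within this error we may replace $x_\pm$ and $p''_\pm$ by their values (6.8). The coefficient of $\sin2\pi Y$ becomes

$$\frac{|1-q^2e^{4i\alpha}|^2}{2\pi N(1-q^2)^2\sin^32\alpha}. \tag{7.3}$$

To average over $A$ we use (6.9), (6.10) and Lemma 4. The Gaussian variances of $X_\pm$ and of $X_+-X_-$ are $4\sum_jv_j\sin^2j\alpha$ and $16\sum_{j\ {\rm even}}v_j\sin^2j\alpha$. Summing the logarithmic series gives, up to $O_*(N^{-1/2})$,

$$\langle e^{iX_\pm}\rangle=\frac{1-q}{|1-qe^{2i\alpha}|}\,e^{-2\nu_s\sin^2\alpha-\kappa_s\sin^22\alpha}\,e^{\mp i\pi r'\Delta_s},$$

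$$\langle e^{i(X_+-X_-)}\rangle=\frac{(1-q^2)^2}{|1-q^2e^{4i\alpha}|^2}\,e^{-4\kappa_s\sin^22\alpha}\,e^{-2\pi ir'\Delta_s}.$$

The explicit dependence on $q$ cancels against (7.2) and (7.3). With $\Theta_s=2\pi(Nr+r'\Delta_s)$ we obtain

$$F_s=Nr+{\rm slow}-\frac{e^{-4\kappa_s\sin^22\alpha}\sin\Theta_s}{2\pi N\sin^32\alpha}+O_*(N^{-3/2}),$$

$$|Z_s|^2=\frac{e^{-4\nu_s\sin^2\alpha-2\kappa_s\sin^22\alpha}\,(1-\sin\Theta_s)}{2\pi N\tau^2\sin2\alpha}+O_*(N^{-3/2}).$$

The difference is (2.6) with parameters $\kappa_s,\nu_s$. Its oscillating term has bounded derivatives in $s$, so (4.3) gives (2.6) for $M$. The function $N(r_N-r)$ is the resulting combination of slow terms.

To differentiate (2.6), note that $S$ is the Fourier transform of a signed measure of eigenvalue differences. By (i), the part of this measure outside $[-6,6]$ is negligible, even with the weight $\omega^2$. Choose a Schwartz function $\varphi$ with $\int\varphi(u)e^{-i\omega u}du=-\omega^2$ on $[-6,6]$. Then $S''=\varphi*S+O(N^{-D})$.

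We insert (2.6), applied on a slightly larger interval. By Taylor's formula the first term gives $r_N''/N+O(N^{-2})$, and $r''=-\pi^{-1}\tan\alpha$. Since $d\Theta/dt=4\cos\alpha+O(1/N)$, the oscillating term is multiplied by $-16\cos^2\alpha$, up to $O(N^{-2})$. This proves (2.7) and completes the proof of Theorem 2. ∎

## 8 Discussion

The Laguerre formula of [1] describes all complex Wigner matrices at times of order $N$, up to a vanishing additive error, once the time is shifted by $\Delta$. The Airy crossover is universal, and the Heisenberg time moves to $2N+\kappa-\nu$.

The amplitude of the oscillations is not universal, as Andreev and Altshuler found for oscillating correlations in disordered metals [14]. The effect can be large. For $\xi=(\pm1\pm i)/\sqrt2$ and $\nu=0$, at $\tau=\sqrt2$, one has $\mathcal D=2e^4-e^2$, about a hundred times the Gaussian value. For every law, $\mathcal D\to1$ as $\tau\to2$.

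There is an independent check at the other end of the ramp, where (2.5) tends to $1+4\nu-8\kappa$. At fixed $t$, the central limit theorem for linear statistics [15] gives $S-S_{\rm GUE}\to\nu J_1(2t)^2+2\kappa J_2(2t)^2$. For large $t$ this multiplies the Gaussian oscillation $-\sin(4t)/8\pi t$ by the same factor $1+4\nu-8\kappa$.

We have not treated the range $1\ll t\ll N$, nor times beyond $N^{3/2-\varepsilon}$. Lemma 1 is specific to the unitary class, so real symmetric matrices are not covered either.

## Appendix A: Reduction of the phase to a cubic

The normal form is that of Chester, Friedman and Ursell [16]. What we need in addition is uniformity with respect to the random phase.

Let $p_\tau$ be a primitive of $\sqrt{4-x^2}-\tau$ on $J$. By compactness it suffices to prove the following for each $\tau\in[\tau_0,2]$. There is a $K$ such that the conclusion of Lemma 3 holds, with uniform bounds, for all smooth $p$ in a small $C^K(J)$ neighborhood of $p_\tau$.

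For $\tau<2$, such a $p$ has exactly two critical points, both nondegenerate. Choose $p_c$ and $\zeta$ so that the cubic has the same critical values, and solve (6.2) on each of the three intervals of monotonicity. The Morse lemma shows that $h$ is smooth at the junctions, with uniform bounds.

For $\tau=2$ we use Theorem 7.5.13 of [17]. Suppose that $p(x,\lambda)$ is smooth, with $\partial_xp=\partial_x^2p=0$ and $\partial_x^3p<0$ at $(0,0)$. Then (6.2) holds near the origin with $h,\zeta,p_c$ smooth in $\lambda$, and $h(0)=\zeta=0$ at $\lambda=0$. If $p(\cdot,0)=p_2$, then $h$ extends to all of $J$ by monotonicity, with bounds uniform for small $\lambda$.

Suppose now that no neighborhood works. Then there are functions $p^{(j)}$ with $\|p^{(j)}-p_2\|_{C^j}\le2^{-j^2}$, for which the conclusion fails with the bound $j$. Take a bump function $\beta$ supported in $(3/4,3/2)$ with $\beta(1)=1$. The family

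$$p(x,\lambda)=p_2(x)+\sum_j\beta(2^j\lambda)\big(p^{(j)}(x)-p_2(x)\big)$$

is smooth, and it equals $p^{(j)}$ at $\lambda=2^{-j}$. This contradicts the preceding paragraph. ∎

## Appendix B: Fluctuations of the phase

Lemma 4 is a quantitative form of the central limit theorem for linear statistics. We derive it by the cumulant method of [15].

Let $\Phi$ be a bounded real combination of $X(x)$ and $X(\tilde x)$, and let $e=\exp(i\lambda\Phi)$ with $0\le\lambda\le1$. Since $X=i(\mathcal L(z)-\mathcal L(\bar z))$ at $z=x+i\eta/2$, we can write $e=\exp\sum_lb_l\mathcal L(z_l)$ with four points $z_l$. Put $m_l=m(z_l)$. The derivatives with respect to $A_{ji}$ are

$$\partial_{ji}G_{ab}=-G_{aj}G_{ib},\qquad \partial_{ji}e=e\sum_lb_lG_{ij}(z_l).$$

For $|{\rm Im}\,z|\ge\eta/2$ we apply the cumulant expansion to the right side of

$$\langle e\,(N+z\,{\rm Tr}\,G)\rangle=\sum_{i,j}\langle A_{ij}G_{ji}\,e\rangle .$$

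All resolvents have norm at most $2/\eta$, and $|e|=1$. The off-diagonal terms beyond the fourth cumulant, and the diagonal terms beyond the second, are therefore $O_*(N^{-1/2})$. In the other terms we use (i) and (iii), and all errors below are $O_*(N^{-1/2})$.

*Second cumulants.* They give the average of $e$ times

$$-\frac qN({\rm Tr}\,G)^2+q\sum_lb_l\frac{m-m_l}{z-z_l}+\nu_s\Big(-m^2+m\sum_lb_lm_l\Big).$$

*Third cumulants.* Each term is $N^{-3/2}$ times a sum, over $i<j$ or over $i>j$, of a product of three resolvent entries. An odd number of these are off-diagonal. If all three are, the term is $O_*(N^{-1})$. If one is, we replace the diagonal entries by their limits, at a cost $O_*(N^{-1/2})$. Then $\sum_{i<j}G_{ij}=O_*(N)$, by (iii) applied for each $i$. The total is $O_*(N^{-1/2})$.

*Fourth cumulants.* Only products of diagonal entries survive. They come from $\frac12\kappa_sN^{-2}\partial_{ij}\partial_{ji}^2(G_{ji}e)$, and give

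$$\kappa_s\Big(-m^4+m^2\sum_lb_lm_l^2\Big)\langle e\rangle .$$

Now substitute ${\rm Tr}\,G=Nm-\mathcal L'$. The term $\mathcal L'^2/N$ is negligible. By (4.2),

$$\frac{m-m_l}{z-z_l}=\frac{mm_l}{1-qmm_l},\qquad \frac{-1}{z+2qm}=\frac{m'}m,\qquad |z+2qm|\ge|{\rm Im}\,z| .$$

We obtain

$$\langle e\mathcal L'(z)\rangle=\langle e\rangle\,\partial_z\Big[-\frac{\nu_sm^2}2-\frac{\kappa_sm^4}4+\sum_lb_l\sum_{j\ge1}v_j(mm_l)^j\Big]+O_*\Big(\frac{N^{-1/2}}{|{\rm Im}\,z|}\Big).$$

Integrate vertically up to $|{\rm Im}\,z|=N$, where $\mathcal L$ and the bracket are $O_*(1/N)$. This gives the same relation for $\langle e\mathcal L(z)\rangle$, without the derivative and with error $O_*(N^{-1/2})$. For $\lambda=0$ these two relations are the statements about $\langle X'\rangle$ and $\langle X\rangle$.

For general $\lambda$, let $\mathcal E_\Phi$ and $\Gamma_\Phi$ be the mean and variance of $\Phi$ computed from (6.3). The integrated relation gives

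$$\partial_\lambda\langle e\rangle=(i\mathcal E_\Phi-\lambda\Gamma_\Phi)\langle e\rangle+O_*(N^{-1/2}).$$

All $v_j$ are nonnegative, so $\Gamma_\Phi\ge0$. Integration from $\lambda=0$ to $1$ yields $\langle e^{i\Phi}\rangle=e^{i\mathcal E_\Phi-\Gamma_\Phi/2}+O_*(N^{-1/2})$. ∎
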